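\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[left=2.8cm,right=2.8cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^n}
\newcommand{\ep}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}^{n-1}}
\newcommand{\tw}{\widetilde w}
\newcommand{\hg}{\widehat\gamma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

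\title[Non-local phase transitions and the Mullins--Sekerka flow]{Non-local phase transitions with conserved mass:\\ Gibbs--Thomson law and convergence\\ to the Mullins--Sekerka flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the non-local Cahn--Hilliard equation of Giacomin and Lebowitz, which describes Kawasaki dynamics with a radial Kac potential, converges to the Mullins--Sekerka flow in dimensions two and three. This limit was predicted by formal asymptotics in 1998. The range of the interaction is of the same order as the width of the interface, and both the logarithmic potential and the degenerate mobility are retained. If the initial data converge, together with their energy, to a smooth set, the limit is the classical flow for as long as that flow exists. For data with merely bounded energy, a subsequence converges for all times to a varifold solution. No convergence of the energy at positive times is assumed. The proof rests on a Gibbs--Thomson law for non-minimizing configurations, obtained without a monotonicity formula for the non-local energy, and on a short weak--strong uniqueness argument for the limit flow.
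\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Diffuse-interface theories describe the boundary between two phases as a layer of small width $\ep$. In the theory of van der Waals, Cahn and Hilliard, this layer is penalized by a gradient term. In models derived from statistical mechanics it is penalized by a non-local interaction, and the free energy of a concentration $m$ on the flat torus $\T$ is
\begin{equation}\label{e:F}
F_\ep(m):=\frac1{4\ep}\int_{\T}\int_{\R^n}J_\ep(h)|m(x+h)-m(x)|^2\,dh\,dx+\frac1\ep\int_{\T}W(m)\,dx .
\end{equation}
Here $J_\ep=\ep^{-n}J(\cdot/\ep)$ is a ferromagnetic Kac potential and $W$ has two wells. Alberti and Bellettini \cite{AB1,AB2} showed that such energies $\Gamma$-converge to a surface energy. Davoli and Tasso \cite{DT} extended this to wells that move with a prescribed temperature field.

These theorems identify the states of least energy. A mixture whose phases are still separating is not in such a state, and one would like to know whether the limiting surface energy also governs its motion. The prototype of \eqref{e:F} is the free energy of the Ising--Kac model at inverse temperature $\beta>1$, whose wells are $\pm m_\beta$. Giacomin and Lebowitz \cite{GL1} derived from the mass-conserving dynamics of this model the equation
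\begin{equation}\label{e:GL}
\partial_t m=\dv\big(\beta(1-m^2)\nabla w\big),\qquad w=\frac1\ep\Big(\frac1\beta\artanh m-J_\ep*m\Big),
\end{equation}
written here on the time scale on which interfaces move. By formal asymptotics they predicted \cite{GL2} that, as $\ep\to0$, the region $E_t$ occupied by the phase $+m_\beta$ follows the Mullins--Sekerka flow
\begin{equation}\label{e:MS}
2m_\beta\,\partial_t\chi_{E_t}=M\Delta w\ \text{ in }\T,\qquad 2m_\beta\,w=\sigma H\ \text{ on }\partial E_t .
\end{equation}
In \eqref{e:MS}, $M=\beta(1-m_\beta^2)$, $H$ is the sum of the principal curvatures (positive for a ball), and $\sigma$ is the surface tension of the $\Gamma$-limit. The second condition is the Gibbs--Thomson law. In this paper we prove the prediction for $n=2,3$.

\subsection{Previous contributions and relevant works}
For the local Cahn--Hilliard equation the limit \eqref{e:MS} was found formally by Pego \cite{Pego}. Alikakos, Bates and Chen \cite{ABC} proved it up to the first singular time, for data close to a matched asymptotic expansion. Chen \cite{Chen} proved subsequential convergence for all times to a varifold solution, and Le \cite{Le} gave a conditional proof by $\Gamma$-convergence of gradient flows. The underlying static problem was studied by Hutchinson and Tonegawa \cite{HT}, and by R\"oger and Tonegawa \cite{RT} for Sobolev chemical potentials. Weak solutions of the limit flow and their uniqueness are treated by Hensel and Stinson \cite{HS} and by Fischer, Hensel, Laux and Simon \cite{FHLS}.

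The results in \cite{Chen,HT,RT} rely on versions of Modica's inequality \cite{Mod}, by which the gradient energy does not exceed the potential energy to leading order. No such inequality is known for \eqref{e:F} when $n\ge2$. For fractional energies of order below $1/2$ there is a monotonicity formula, used by Millot, Sire and Wang \cite{MSW}, but the limit is then non-local.

For Kac potentials, the non-conservative dynamics has a comparison principle, and its convergence to mean curvature flow is classical \cite{DOPT1,KS}. Equation \eqref{e:GL} has no such principle. The stability of its planar fronts is known \cite{CO}. Non-local Cahn--Hilliard equations are also known to converge to local ones when the range of $J$ shrinks at fixed interface width \cite{DST,AH}. In \eqref{e:GL} the two lengths coincide, and no local diffuse model intervenes. To our knowledge, no proof of the limit from \eqref{e:GL} to \eqref{e:MS} was available, even for short times.

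\subsection{Main results of the paper}
Theorem \ref{t:classical} states that solutions of \eqref{e:GL} converge to a smooth solution of \eqref{e:MS} on its whole interval of existence, together with their energy and dissipation. The initial data need only converge in $L^2$ and in energy. Theorem \ref{t:global} covers data with bounded energy and continues past singularities. Both depend on a static result, Theorem \ref{t:static}: configurations with bounded energy and bounded dissipation converge to an integral varifold that satisfies the Gibbs--Thomson law.

We treat the model of \cite{GL2}, with a radial kernel and constant temperature. The anisotropic kernels and moving wells allowed in the $\Gamma$-convergence theory of \cite{DT} are not covered, and we obtain no rate of convergence.

\subsection{The Gibbs--Thomson law}
We show that almost all of the diffuse interface looks, at scale $\ep$, like the planar optimal profile. There are three ingredients.

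First, we slide spherical copies of the profile against the configuration and count the contact points, in the spirit of Savin \cite{Sav}. This finds a fixed proportion of nearly planar points in each ball where the interface has bounded density.

Second, we prove that the density is bounded at most points. The stress tensor of \eqref{e:F} has, on average, positive trace on every two-plane. This bounds the entropy of the interface after smoothing by the heat flow, and replaces the monotonicity formula. De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR} also control entropy dissipation by a divergence constraint, for measures on thin sets.

Third, a pigeonhole argument over scales turns a fixed proportion into almost all. Integrality then follows from the argument of Allard's strong constancy lemma \cite{All86}, which was used for local phase fields by De Rosa and Pigati \cite{DRP}.

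\subsection{The passage to classical solutions}
We compare the limit with the smooth flow in $H^{-1}$. As in \cite{FHLS}, we use Allard's regularity theorem when the dissipation is moderate and treat large dissipation separately. We do not, however, need a relative energy estimate of quadratic order. The elementary bound \eqref{e:linear}, which is only linear in the distance, is enough to close the argument.

\subsection{Outline of the paper}
Section \ref{s:setting} contains the assumptions and the statements. Section \ref{s:prelim} collects a priori estimates. The sliding argument is in Section \ref{s:sliding} and the entropy bound in Section \ref{s:entropy}. The three theorems are proved in Sections \ref{s:GT}, \ref{s:global} and \ref{s:classical}.

\section{Setting of the problem and main results}\label{s:setting}

\subsection{Notation}
Throughout, $n\in\{2,3\}$ and $\T=\R^n/\mathbb Z^n$. Functions on $\T$ are identified with periodic functions. We write $\delta_h\phi=\phi(\cdot+h)-\phi$, and $\phi^\tau=G_\tau*\phi$ with $G_\tau(x)=(4\pi\tau)^{-n/2}\exp(-|x|^2/4\tau)$.

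A varifold $V$ always has dimension $n-1$, and hyperplanes are identified with orthogonal projections $P$. The weight of $V$ is $\|V\|$, and its first variation is $\delta V(X)=\int P:DX\,dV$. We use three classical results.
\begin{enumerate}[label=(A.\arabic*)]
\item\label{A1} A varifold with bounded first variation and positive upper density $\|V\|$-a.e.\ is rectifiable \cite{All72}.
\item\label{A2} Let $V_k$ be integral varifolds with mean curvature bounded in $L^p(\|V_k\|)$, $p>n-1$. Suppose that $\|V_k\|$ converges weakly to the area measure of a compact smooth hypersurface $\Sigma$. Then, for large $k$, $V_k$ is a normal graph over $\Sigma$ with multiplicity one, and the height tends to $0$ in $C^1$ \cite{All72}.
\item\label{A3} If a measure on $\T$ satisfies $\lambda(B_r(x))\le Ar^{n-1}$ for all $x$ and $r\le1$, then $\int|\phi|\,d\lambda\le CA\|\phi\|_{W^{1,1}}$ for $\phi\in C^1(\T)$ \cite[Theorem 5.12.4]{Zie}.
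\end{enumerate}

\subsection{The kernel and the double-well potential}
We assume:
\begin{enumerate}[label=(K.\arabic*)]
\item\label{K1} $J\in C_c^\infty(B_1)$ is radial and non-negative, $J(0)>0$, and $\int J=1$;
\item\label{K2} the marginal $J^1(t):=\int_{\R^{n-1}}J(h',t)\,dh'$ is non-increasing for $t>0$.
\end{enumerate}
Condition \ref{K2} is automatic for $n=3$. For $n=2$ it holds whenever $J$ is radially non-increasing.

Fix $\beta>1$, put $g(t):=\tanh(\beta t)$, and let $m_\beta$ be the positive fixed point of $g$. The potential $W\in C([-1,1])$ is defined by
\[
W'(t)=\beta^{-1}\artanh t-t,\qquad W(\pm m_\beta)=0 .
\]
It is comparable to $(|t|-m_\beta)^2$ on $[-1,1]$. Since $g'(m_\beta)<1$, we can fix $\kappa\in(0,m_\beta/4)$ such that
\begin{equation}\label{e:kappa}
g'(t)\le1-\kappa\qquad\text{for }|t|\ge m_\beta-2\kappa .
\end{equation}
For $E\subset\T$ we write $m_E:=m_\beta(2\chi_E-1)$.

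\subsection{The optimal profile and the surface tension}
There is a smooth odd function $\gamma\colon\R\to(-m_\beta,m_\beta)$ with $\gamma=g(J^1*\gamma)$ and $\gamma'>0$, which converges exponentially to $\pm m_\beta$ at $\pm\infty$ \cite{DOPT2,Pre}. It solves the optimal profile problem of \cite{AB1,DT}, and the surface tension is
\[
\sigma:=\frac14\int_\R\int_\R J^1(h)|\delta_h\gamma(t)|^2\,dh\,dt+\int_\R W(\gamma)\,dt .
\]
We also use $\hg:=J^1*\gamma$. It satisfies $\hg=J^1*g(\hg)$ and $\hg'>0$, and has the same limits as $\gamma$.

\subsection{The evolution and its limit}
For $m\in C^\infty(\T;(-1,1))$, let $w$ be the chemical potential in \eqref{e:GL}. We define its truncation and the dissipation by
\[
\tw:=\max\{-\ep^{-1},\min\{w,\ep^{-1}\}\},\qquad \cD_\ep(m):=\int_{\T}\beta(1-m^2)|\nabla w|^2\,dx .
\]
Equation \eqref{e:GL} reads $\ep\partial_tm=\Delta m-\beta\dv((1-m^2)\nabla J_\ep*m)$. Every initial datum in $C^\infty(\T;(-1,1))$ gives a global smooth solution, which stays in $(-1,1)$ by the maximum principle; see \cite{GL2}. These are the solutions we consider. They conserve $\int m$ and satisfy
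\begin{equation}\label{e:energy}
F_\ep(m(t))+\int_s^t\cD_\ep(m)\,dt'=F_\ep(m(s)),\qquad 0\le s\le t .
\end{equation}

Fix a smooth non-decreasing $\Psi$ with $\Psi(t)=\pm1$ for $\pm t\ge\kappa$. To $m$ we associate $\zeta:=\Psi(J_\ep*m)$ and the diffuse varifold
\[
V_\ep(\phi):=\frac12\int_{\T}\phi(x,P_\zeta(x))|\nabla\zeta|\,dx,\qquad P_\zeta:=I-\frac{\nabla\zeta\otimes\nabla\zeta}{|\nabla\zeta|^2}.
\]

\begin{definition}[Gibbs--Thomson pair]
Let $E\subset\T$ have finite perimeter. We call $(V,w)$ a Gibbs--Thomson pair for $E$ if $V$ is an integral varifold, $\|V\|\ge|D\chi_E|$, $w\in H^1(\T)$, and
\begin{equation}\label{e:GT}
\sigma\,\delta V(X)=2m_\beta\int_E\dv(wX)\,dx\qquad\text{for all }X\in C^1(\T;\R^n).
\end{equation}
\end{definition}

A \emph{smooth solution} of \eqref{e:MS} on $[0,t_*]$ consists of open sets $\bar E_t$, whose non-empty smooth boundaries depend smoothly on $t$, and of a continuous potential $\bar w$ that is smooth in $(x,t)$ up to the interface from either side. Smooth initial sets generate such solutions for a short time; cf.\ \cite{ES}.

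\subsection{Main results}
The first result concerns a single time.

\begin{theorem}[Gibbs--Thomson law]\label{t:static}
Assume \ref{K1}--\ref{K2}. Along a sequence $\ep\to0$, let $m_\ep\in C^\infty(\T;(-1,1))$ satisfy
\[
\sup_\ep\big(F_\ep(m_\ep)+\cD_\ep(m_\ep)\big)<\infty,\qquad \limsup_{\ep\to0}\Big|\int_{\T}m_\ep\,dx\Big|<m_\beta .
\]
Then $(\tw_\ep)$ is bounded in $H^1(\T)$. Along a subsequence,
\[
m_\ep\to m_E\ \text{in }L^2,\qquad \tw_\ep\rightharpoonup w\ \text{in }H^1,\qquad V_\ep\to V,\qquad F_\ep(m_\ep)\to\sigma\|V\|(\T),
\]
where $(V,w)$ is a Gibbs--Thomson pair for $E$.
\end{theorem}

Along the evolution, the pair $(V_\ep,\tw_\ep)$ might oscillate in time. We record this by a probability measure $\pi_t$ on pairs $(V,w)$, and denote the average with respect to $\pi_t$ by $\langle\cdot\rangle$.

\begin{theorem}[Convergence for all times]\label{t:global}
Assume \ref{K1}--\ref{K2}. Let $m_\ep$ solve \eqref{e:GL}, with $\sup_\ep F_\ep(m_\ep(0))<\infty$ and $\limsup_\ep|\int m_\ep(0)|<m_\beta$. Along a subsequence, $m_\ep(t)\to m_{E_t}$ in $L^2(\T)$ locally uniformly in $t\ge0$, and $F_\ep(m_\ep(t))\to F(t)$ for every $t\ge0$. Moreover, there is a measurable family $(\pi_t)$ such that:
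\begin{enumerate}[(i)]
\item for a.e.\ $t$, $\pi_t$-a.e.\ $(V,w)$ is a Gibbs--Thomson pair for $E_t$ with $\sigma\|V\|(\T)=F(t)$;
\item $2m_\beta\,\partial_t\chi_{E_t}=M\dv\langle\nabla w\rangle$ in distributions;
\item $F(t)+M\int_s^t\langle\|\nabla w\|_2^2\rangle\,dt'\le F(s)$ for all $0\le s\le t$.
\end{enumerate}
\end{theorem}

Since \eqref{e:GT} is linear in $(V,w)$, it also holds for $(\langle V\rangle,\langle w\rangle)$. Averaging thus gives a varifold solution of the kind introduced in \cite{Chen}.

\begin{theorem}[Convergence to the classical flow]\label{t:classical}
Assume \ref{K1}--\ref{K2}. Let $(\bar E_t,\bar w)$ be a smooth solution of \eqref{e:MS} on $[0,t_*]$. Let $m_\ep$ solve \eqref{e:GL}, with
\[
m_\ep(0)\to m_{\bar E_0}\ \text{in }L^2(\T),\qquad F_\ep(m_\ep(0))\to\sigma\Per(\bar E_0).
\]
Then, as $\ep\to0$ and uniformly in $t\in[0,t_*]$,
\[
m_\ep(t)\to m_{\bar E_t}\ \text{in }L^2(\T),\qquad F_\ep(m_\ep(t))\to\sigma\Per(\bar E_t).
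\]
In addition, $\sqrt{\beta(1-m_\ep^2)}\,\nabla w_\ep\to\sqrt M\,\nabla\bar w$ in $L^2(\T\times(0,t_*))$.
\end{theorem}

Thus any smooth recovery sequence with values in $(-1,1)$ is an admissible family of initial data.

\section{Preliminary estimates}\label{s:prelim}

In Sections \ref{s:prelim}--\ref{s:GT}, $(m_\ep)$ is as in Theorem \ref{t:static}, $\ep$ is small, and constants do not depend on $\ep$. Objects with the index $\ep$ live on $\T$. Objects without it are written in microscopic variables, so that $m(x)=m_\ep(\ep x)$. Their norms and cardinalities refer to one period cell, and are compared with
\[
N:=\ep^{1-n}.
\]
We set
\[
v:=J*m,\qquad q:=m-g(v),\qquad f:=J*q,\qquad e_0:=\frac14\int J(h)|\delta_hm|^2\,dh,\qquad e:=e_0+W(m).
\]
Then $\int e=NF_\ep(m_\ep)$, all derivatives of $v$ are bounded uniformly in $\ep$, and
\begin{equation}\label{e:v}
v=J*g(v)+f .
\end{equation}
The diffuse interface is $\Gamma:=\{|v|\le m_\beta-\kappa\}$, and $d:=\dist(\cdot,\Gamma)$. We fix a maximal $1$-separated periodic subset $\cP$ of $\Gamma$.

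\subsection{Consequences of the energy bound}
The first lemma does not use the dissipation.

\begin{lemma}\label{l:energy}
We have $|m-m_\beta\sgn v|^2\le Ce$, and $\int_{B_{1/2}(x)}e\ge c$ for $x\in\Gamma$. Moreover,
\begin{equation}\label{e:transl}
\#\cP\le CN,\qquad \|\delta_hm\|_2^2\le C(1+|h|)N\quad\text{for all }h\in\R^n .
\end{equation}
\end{lemma}

\begin{proof}
Since $|m-v|^2\le4e_0$ and $(|m|-m_\beta)^2\le CW(m)$, we have $(|v|-m_\beta)^2\le Ce$. This gives the first claim. As $v$ is Lipschitz, it also gives the second claim and the bound on $\#\cP$. If $v(x)$ and $v(x+h)$ have opposite signs, the segment $[x,x+h]$ passes within distance $1$ of $\cP$. The set of such $x$ has measure at most $C(1+|h|)\#\cP$, and \eqref{e:transl} follows.
\end{proof}

On $\T$, \eqref{e:transl} reads $\|\delta_hm_\ep\|_2^2\le C(\ep+|h|)$. Hence $(m_\ep)$ is precompact in $L^2$, and its limits are of the form $m_E$ with $\Per(E)<\infty$. The assumption on the mean gives $0<|E|<1$, and so $\cP\neq\emptyset$. Finally $|\nabla\zeta|\le C\chi_\Gamma$, so the varifolds $V_\ep$ have bounded mass.

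\subsection{The stress tensor and the chemical potential}
Define the symmetric matrix field
\begin{equation}\label{e:T}
T(x):=\big(W(m)+2e_0\big)(x)\,I+\frac14\int_0^1\!\!\int h\otimes\nabla J(h)\,|\delta_hm(x-\theta h)|^2\,dh\,d\theta,
\end{equation}
and put $T_\ep:=\ep^{-1}T(\cdot/\ep)$. By \eqref{e:transl}, $\|T_\ep\|_1\le C$. For $X\in C_c^1$, symmetrization and integration by parts give
\begin{align*}
&\int(J*m-m)\,X\cdot\nabla m\\
&\quad=\frac14\iint|m(x)-m(y)|^2\Big[J(x-y)\big(\dv X(x)+\dv X(y)\big)+\nabla J(x-y)\cdot\big(X(x)-X(y)\big)\Big].
\end{align*}
Writing $X(x)-X(y)$ as an integral along the segment, we see that this equals $\int(T-W(m)I):DX$. Since $J*m-m=W'(m)-\ep w_\ep(\ep\,\cdot)$, we obtain
\begin{equation}\label{e:div}
\dv T_\ep=w_\ep\nabla m_\ep .
\end{equation}

\begin{lemma}\label{l:w}
For every $m_\ep\in C^\infty(\T;(-1,1))$,
\begin{equation}\label{e:w1}
\|\nabla\tw_\ep\|_2^2\le C\cD_\ep(m_\ep),\qquad \ep\|\tw_\ep\|_2^2\le CF_\ep(m_\ep).
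\end{equation}
Under the assumptions of Theorem \ref{t:static} we also have $\|\tw_\ep\|_{H^1}\le C$, $\|q\|_2^2\le C\ep N$, and
\begin{equation}\label{e:div2}
\dv T_\ep=\tw_\ep\nabla m_\ep+b_\ep,\qquad \|b_\ep\|_1\le C\ep^2 .
\end{equation}
\end{lemma}

\begin{proof}
Where $|w_\ep|\le1/\ep$ we have $|\artanh m_\ep|\le2\beta$, so the mobility is bounded below. This proves the first inequality in \eqref{e:w1}. The second follows from $\ep w_\ep=W'(m_\ep)+m_\ep-J_\ep*m_\ep$ and $\min\{1,|W'|\}\le C\sqrt W$.

In particular the mean of $\tw_\ep$ is $O(\ep^{-1/2})$. By the Sobolev--Poincar\'e inequality in $L^4$, the set $Z:=\{|w_\ep|>1/\ep\}$ then has measure at most $C\ep^4$. We have $\ep|w_\ep|(1-m_\ep^2)^{1/2}\le C$ and
\[
\nabla m_\ep=\beta(1-m_\ep^2)(\ep\nabla w_\ep+\nabla J_\ep*m_\ep).
\]
Hence $b_\ep:=(w_\ep-\tw_\ep)\nabla m_\ep$ satisfies $|b_\ep|\le C\chi_Z\big((1-m_\ep^2)^{1/2}|\nabla w_\ep|+\ep^{-2}\big)$, which gives \eqref{e:div2}.

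We bound the mean of $\tw_\ep$ as in \cite{Chen}. Along any subsequence with $m_\ep\to m_E$, choose a smooth $X$ with $\int m_E\dv X\ne0$. By \eqref{e:div2}, $\int m_\ep\dv(\tw_\ep X)$ is bounded. Since $\nabla\tw_\ep$ is bounded in $L^2$, so is the mean of $\tw_\ep$.

Finally, $m=g(v+\ep w_\ep(\ep\,\cdot))$, so $|q|\le C\ep|\tw_\ep(\ep\,\cdot)|$ and $\|q\|_2^2\le C\ep^{2-n}$.
\end{proof}

We call $x\in\cP$ \emph{$s$-quiet} if $\|J\|_2\|q\|_{L^2(B_{2s+1}(x))}\le1/s$. In that case $|f|\le1/s$ in $B_{2s}(x)$. By Lemma \ref{l:w}, for every fixed $s\ge1$,
\begin{equation}\label{e:quiet}
\#\{x\in\cP:\ x\text{ is not $s$-quiet}\}\le C(s)\,\ep N .
\end{equation}

\subsection{Decay away from the interface}
Let $z:=\big||v|-m_\beta\big|\le1$. If $d(x)>1$, then $v$ has a fixed sign in $B_1(x)$, and \eqref{e:v} and \eqref{e:kappa} give $z(x)\le(1-\kappa)J*z(x)+|f(x)|$. By iteration, for all integers $0\le k<d(x)$,
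\begin{equation}\label{e:decay}
z(x)\le(1-\kappa)^k+\sum_{j<k}(1-\kappa)^j\,(J^{*j}*|f|)(x),
\end{equation}
where $J^{*j}$ is the $j$-fold convolution. We also have $|m-m_\beta\sgn v|\le|q|+\beta z$. The fields $e$ and $T$ are bounded, and at $x$ they involve only values of $m$ in $B_1(x)$. Therefore
\begin{equation}\label{e:tail}
e+|T|\le C\exp(-cd)+e',\qquad\text{with }\ \|e'\|_1\le C\|q\|_2^2\le C\ep N .
\end{equation}

\section{Sliding of optimal profiles}\label{s:sliding}

In this section we find many points near which the configuration is almost planar.

\begin{definition}[Planar points]
For $\rho\ge1$, let $\cP_\rho$ be the set of $x\in\cP$ for which there are $t\in\R$ and a unit vector $\nu$ with
\[
|v(x+h)-\hg(t+\nu\cdot h)|\le1/\rho\qquad\text{for all }|h|\le\rho .
\]
\end{definition}

The sets $\cP_\rho$ decrease as $\rho$ grows.

\begin{lemma}[Contact points]\label{l:contact}
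There are $c,R_0>0$ and a function $\rho(R)$, tending to $\infty$ with $R$, with the following property. If $R\ge R_0$, $d(y_0)=4R$, and $|f|\le1/R$ in $B_{20R}(y_0)$, then
\[
\#\big(\cP_{\rho(R)}\cap B_{9R}(y_0)\big)\ge cR^{n-1}.
\]
\end{lemma}

\begin{proof}
Replacing $m$ by $-m$ if necessary, we assume that $v<0$ in $B_{4R}(y_0)$.

\textbf{Step 1: Sliding.} By \eqref{e:decay}, $v\le-m_\beta+C_1/R$ in $B_{3R}(y_0)$. Iterating the inequality
\[
(v-m_\beta)^+\le(1-\kappa)J*(v-m_\beta)^++|f|,
\]
we also get $v\le m_\beta+C_1/R$ in $B_{10R}(y_0)$. Let $a:=C_2/R$, with $C_2>C_1+1$ to be chosen. For $y\in B_R(y_0)$ and $s\in[R,6R]$, put
\[
\phi(x):=\hg(|x-y|-s)+a .
\]
For $R$ large, $\phi>v$ at all points of $B_{10R}(y_0)$ with $|x-y|\le2R$ or $|x-y|\ge s+R$. In particular $\phi>v$ in the whole ball when $s=R$. When $s=6R$, we have $\phi<v$ at a point of $\Gamma$ nearest to $y$. Hence there are $s$ and a point $x_y$ with $2R\le|x_y-y|\le7R$ such that
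\[
z:=\phi-v\ge0\ \text{ in }B_{10R}(y_0),\qquad z(x_y)=0 .
\]

\textbf{Step 2: The configuration near a contact point.} In $B_R(x_y)$, the function $|\cdot-y|$ differs from an affine function with unit gradient by $O(1/R)$ on each unit ball. The equation for $\hg$ therefore gives $J*g(\phi-a)\le\phi-a+C_0/R$ there. By \eqref{e:v},
\begin{equation}\label{e:z}
z\ge J*\big(g(\phi)-g(v)\big)+a-J*\big(g(\phi)-g(\phi-a)\big)-\frac{C_0+1}R\qquad\text{in }B_R(x_y).
\end{equation}
Fix $C_3$ such that $|\hg(t)|\ge m_\beta-\kappa$ for $|t|\ge C_3-1$, and let $t_y:=|x_y-y|-s$. If $|t_y|\ge C_3$, then \eqref{e:z} at $x_y$ and \eqref{e:kappa} give $0\ge\kappa a-(C_0+1)/R$. We exclude this by taking $C_2>(C_0+1)/\kappa$. Thus $|t_y|<C_3$.

Since $g'$ is bounded below on bounded sets, \eqref{e:z} also gives $z\ge cJ*z-C/R$ in $B_R(x_y)$. Iterating from $z(x_y)=0$, we get $(J^{*k}*z)(x_y)\le C(k)/R$ for $k<R$. As $J(0)>0$, the function $J^{*k}$ is bounded below on any given ball once $k$ is large. With $\nu_y:=(x_y-y)/|x_y-y|$, we conclude that for each fixed $\rho$ and all large $R$,
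\begin{equation}\label{e:close}
\int_{B_\rho}|v(x_y+h)-\hg(t_y+\nu_y\cdot h)|\,dh\le\frac{C(\rho)}R .
\end{equation}
Both functions are Lipschitz, so they are uniformly close on balls whose radii tend to infinity with $R$. In particular $v$ vanishes somewhere in $B_{C_3+1}(x_y)$. Hence $B_{C_3+2}(x_y)$ contains a point of $\cP_{\rho(R)}$, for a suitable $\rho(R)\to\infty$.

\textbf{Step 3: Counting.} Suppose that $|x_y-x_{y'}|\le2$. We compare the two estimates \eqref{e:close} on $B_1(x_y)$. Since $\hg'$ is bounded below on compact sets, the two affine arguments of $\hg$ differ by at most $C/R$ in $L^1(B_1(x_y))$. Hence $|\nu_y-\nu_{y'}|\le C/R$, and $y'$ lies within distance $C$ of the line $x_y+\R\nu_y$.

The centers whose contact point is within distance $2$ of $x_y$ therefore lie in a subset of $B_R(y_0)$ of volume at most $CR$. Since $|B_R|=cR^n$, a maximal $2$-separated set of contact points has at least $cR^{n-1}$ elements. Step 2 concludes the proof.
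\end{proof}

\begin{proposition}\label{p:density}
There is $c_0>0$ such that the following holds whenever $x\in\Gamma$, $s\ge1$, and $|f|\le1/s$ in $B_{2s}(x)$.
\begin{enumerate}[(a)]
\item $\#(\cP\cap B_s(x))\ge c_0s^{n-1}$.
\item If $\#(\cP\cap B_s(x))\le\Lambda s^{n-1}$ and $s\ge s_\Lambda$, then $\#(\cP_{\rho_\Lambda(s)}\cap B_s(x))\ge c_\Lambda s^{n-1}$.
\end{enumerate}
Here $s_\Lambda,c_\Lambda>0$ and the function $\rho_\Lambda$ depend only on $\Lambda,n,J,\beta$, and $\rho_\Lambda(s)\to\infty$ as $s\to\infty$.
\end{proposition}

\begin{proof}
Let $\lambda\le1/10$ and $\lambda s\ge4R_0$. The assumption on $f$ is inherited at scale $\lambda s$ by all points of $\Gamma\cap B_s(x)$. Suppose that (a) holds at that scale and that $\#(\cP\cap B_s(x))\le\Lambda s^{n-1}$.

If $d<\lambda s$ throughout $B_{s/2}(x)$, then $B_s(x)$ contains $c\lambda^{-n}$ disjoint balls of radius $\lambda s$ centered on $\Gamma$. Counting the points of $\cP$ in them gives $\lambda\ge c'c_0/\Lambda$, where $c'=c'(n)$. We therefore choose
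\[
\lambda:=\min\{1/10,\ c'c_0/(2\Lambda)\}.
\]
Since $d(x)=0$, there is then $y_0\in B_{s/2}(x)$ with $d(y_0)=\lambda s$. Lemma \ref{l:contact} with $R=\lambda s/4$ gives
\begin{equation}\label{e:void}
\#\big(\cP_{\rho(\lambda s/4)}\cap B_s(x)\big)\ge c\,(\lambda s/4)^{n-1}.
\end{equation}

For $\Lambda=c_0$, the number $\lambda=\lambda_0$ does not depend on $c_0$. Put $s_0:=4R_0/\lambda_0$ and $c_0:=\min\{s_0^{1-n},c(\lambda_0/4)^{n-1}\}$. Then (a) is trivial for $s\le s_0$. If it holds at scale $\lambda_0s$ and fails at scale $s$, then \eqref{e:void} gives a contradiction. This proves (a) by induction, and (b) is \eqref{e:void}.
\end{proof}

\section{The entropy bound}\label{s:entropy}

We now show that, at any fixed microscopic scale, few points of the interface have high density. We use the measure on $\T$
\[
\mu_\ep:=\ep^{n-1}\sum_{x\in\cP}\delta_{\ep x},
\]
which has bounded mass, and the error function
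\[
\omega(\tau):=\ep\tau^{-1/2}+\tau^{1/4},\qquad \ep^2\le\tau\le1 .
\]
Note that $\int_{\ep^2}^1\omega^{1/2}\,d\tau/\tau\le C$.

\subsection{Positivity of the stress on two-planes}

\begin{lemma}\label{l:plane}
For $\ep^2\le\tau\le1$ there is $\mathcal E\ge0$ with $\|\mathcal E\|_{L^1(\T)}\le C\omega(\tau)$ such that, for every orthogonal projection $\Pi$ of rank two,
\[
\tr(\Pi\,T_\ep^\tau)\ge2\ep^{-1}W(m_\ep)^\tau-\mathcal E .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: A Fourier inequality.} Write
\[
\mathsf j(|\xi|):=\int J(h)(1-\cos h\cdot\xi)\,dh=\int J^1(t)(1-\cos t|\xi|)\,dt .
\]
By \ref{K2}, $J^1$ is a positive superposition of indicator functions of symmetric intervals. Hence $\mathsf j(k)/k^2$ is a positive superposition of the functions $(ak-\sin ak)/(ak)^3$, $a>0$. These are non-increasing in $k>0$ by the Cusa--Huygens inequality $3\sin t\le t(2+\cos t)$, $t\ge0$. That inequality follows from
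\[
\Big(t-\frac{3\sin t}{2+\cos t}\Big)'=\frac{(1-\cos t)^2}{(2+\cos t)^2}.
\]
Thus $k\,\mathsf j'(k)\le2\mathsf j(k)$. Let $\mathcal K(h):=J(h)+\frac14\Pi h\cdot\nabla J(h)$. By Plancherel's theorem and an integration by parts in $h$, every $\phi\in L^2(\R^n)$ satisfies
\begin{equation}\label{e:Q}
\int\mathcal K(h)\|\delta_h\phi\|_{L^2(\R^n)}^2\,dh=\frac12\int\Big(2\mathsf j(|\xi|)-\frac{|\Pi\xi|^2}{|\xi|}\,\mathsf j'(|\xi|)\Big)|\hat\phi(\xi)|^2\,d\xi\ge0 .
\end{equation}

\textbf{Step 2: Localization.} Let $s:=\sqrt\tau/\ep\ge1$, fix $y\in\R^n$, and put $\psi:=G_{s^2}^{1/2}(\cdot-y)$. By \eqref{e:T},
\[
\int\psi^2\tr\Pi(T-W(m)I)=\iint|\delta_hm(x)|^2\Big[J(h)\psi^2(x)+\frac14\Pi h\cdot\nabla J(h)\int_0^1\psi^2(x+\theta h)\,d\theta\Big]dh\,dx .
\]
The bracket vanishes for $|h|\ge1$, and it differs from $\mathcal K(h)\psi(x)\psi(x+h)$ by at most $Cs^{-1}G_{2s^2}(x-y)$. With $\tilde m:=m-m(y)$ we have the identity
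\[
\psi(x)\psi(x+h)|\delta_hm|^2=|\delta_h(\psi\tilde m)|^2-\delta_h\psi\;\delta_h(\psi\tilde m^2).
\]
The first term contributes a non-negative amount, by \eqref{e:Q}. Since $\mathcal K$ is even, the second contributes
\[
\int\psi\tilde m^2\int\mathcal K(h)(\delta_h\psi+\delta_{-h}\psi)\,dh\,dx\ \ge\ -Cs^{-2}\int G_{2s^2}(x-y)\tilde m^2(x)\,dx .
\]
The total error is therefore at most
\[
Cs^{-1}\Big(G_{2s^2}*\int_{B_1}|\delta_hm|^2\,dh\Big)(y)+Cs^{-2}\int G_{2s^2}(h)|\delta_hm(y)|^2\,dh .
\]
This does not depend on $\Pi$, and by \eqref{e:transl} its integral in $y$ is at most $CN/s$. Rescaling gives the claim.
\end{proof}

Next we transfer the stress to the points of $\cP$.

\begin{lemma}\label{l:S}
There are $c_1>0$ and a symmetric matrix-valued measure $S_\ep$ with $|S_\ep|\le C\mu_\ep$ such that, for $\ep^2\le\tau\le1$,
\[
\|\dv S_\ep^\tau\|_1\le C\tau^{-1/2}\omega(\tau),\qquad \tr(\Pi S_\ep^\tau)\ge2c_1\mu_\ep^\tau-\mathcal E'
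\]
for all $\Pi$ of rank two, where $\mathcal E'\ge0$ and $\|\mathcal E'\|_1\le C\omega(\tau)$.
\end{lemma}

\begin{proof}
By \eqref{e:tail}, $T=T'+T''$ with symmetric fields such that $|T'|\le C\exp(-cd)$ and $\|T''\|_1\le C\ep N$. Move $T'(x)\,dx$ to a point of $\cP$ nearest to $x$, which is at distance at most $d(x)+1$. Let $S_\ep$ be the resulting measure, rescaled like $T_\ep$. Then $|S_\ep|\le C\mu_\ep$, and the first moment of the displacement is at most $C\ep$. Hence
\begin{equation}\label{e:move}
\|(T_\ep-S_\ep)^\tau\|_1+\sqrt\tau\,\|\nabla(T_\ep-S_\ep)^\tau\|_1\le C\ep\tau^{-1/2}.
\end{equation}

By \eqref{e:transl}, $\|m_\ep-m_\ep^\tau\|_2+\sqrt\tau\|\nabla m_\ep^\tau\|_2\le C\tau^{1/4}$. We write
\[
\tw_\ep\nabla m_\ep=\tw_\ep\nabla m_\ep^\tau+\nabla\big(\tw_\ep(m_\ep-m_\ep^\tau)\big)-(m_\ep-m_\ep^\tau)\nabla\tw_\ep
\]
and deduce that $\|(\tw_\ep\nabla m_\ep)^\tau\|_1\le C\tau^{-1/4}$. With \eqref{e:div2} and \eqref{e:move}, this proves the bound on the divergence.

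If $|v|\le m_\beta-\kappa/2$, then $|g(v)|\le m_\beta-c$, and so $W(m)+q^2\ge c$. Thus $\int_{B_{1/2}(x)}(W(m)+q^2)\ge c$ for each $x\in\cP$. Since $\|q\|_2^2\le C\ep N$, the same displacement estimate shows that $\mu_\ep^\tau\le C\ep^{-1}W(m_\ep)^\tau$, up to an error of $L^1$-norm at most $C\ep\tau^{-1/2}$. Lemma \ref{l:plane} and \eqref{e:move} now give the second inequality.
\end{proof}

\subsection{Entropy and density}

\begin{proposition}\label{p:entropy}
For $\ep^2\le\tau\le1$, the quantity
\[
\mathcal S_\ep(\tau):=\int_{\T}\mu_\ep^\tau\log\big(\sqrt\tau\,\mu_\ep^\tau\big)\,dx
\]
satisfies $|\mathcal S_\ep(\tau)|\le C$. Moreover, for every fixed $s\ge1$ and $\Lambda\ge2$,
\begin{equation}\label{e:high}
\limsup_{\ep\to0}\frac1N\,\#\big\{x\in\cP:\ \#(\cP\cap B_s(x))>\Lambda s^{n-1}\big\}\le\frac C{\log\Lambda},
\end{equation}
with $C$ independent of $s$ and $\Lambda$.
\end{proposition}

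\begin{proof}
\textbf{Step 1: Identities for the heat flow.} We abbreviate
\[
\mu:=\mu_\ep^\tau,\qquad p:=\nabla\log\mu,\qquad A:=S_\ep^\tau/\mu,\qquad b:=\dv S_\ep^\tau .
\]
The field $A$ is uniformly bounded. Direct computations give
\begin{equation}\label{e:heat}
\mathcal S_\ep'=\frac{\mu_\ep(\T)}{2\tau}-\int|p|^2\mu,\qquad \frac d{d\tau}\int|A|^2\mu=-2\int|\nabla A|^2\mu,\qquad Ap=\frac b\mu-\dv A .
\end{equation}
In particular $\int_{\ep^2}^1\int|\nabla A|^2\mu\,dx\,d\tau\le C$. The function $\log\mu+|x|^2/4\tau$ is convex, so $Dp\ge-I/2\tau$. By Jensen's inequality, $\int|p|^4\mu\le C\tau^{-2}$.

Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $A$, and set
\[
\mathcal B:=\{\lambda_1+\lambda_2<c_1\}\cup\{|p|^2>(\tau\omega)^{-1}\}.
\]
On the first of these sets $c_1\mu\le\mathcal E'$, by Lemma \ref{l:S}. Chebyshev's inequality applies to the second. Hence $\int_{\mathcal B}\mu\le C\omega$, and by the Cauchy--Schwarz inequality
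\begin{equation}\label{e:B}
\int_{\mathcal B}|p|^2\mu\le C\tau^{-1}\omega^{1/2}.
\end{equation}
The last identity in \eqref{e:heat} gives $|Ap|^2\mu\le C|\nabla A|^2\mu+C|p||b|$. By Lemma \ref{l:S},
\begin{equation}\label{e:Bc}
\int_{\T\setminus\mathcal B}|Ap|^2\mu\le C\int|\nabla A|^2\mu+C\tau^{-1}\omega^{1/2}.
\end{equation}

\textbf{Step 2: The degenerate direction.} Choose a smooth function $\vartheta$ on symmetric matrices, with values in $[0,1]$ and compact support in $\{\lambda_1<\lambda_2\}$. We require $\vartheta=1$ near the compact set
\[
\{|A|\le C,\ \lambda_1+\lambda_2\ge c_1,\ |\lambda_1|\le c_1/4\}.
\]
Let $a:=\vartheta(A)\nu(A)$, where $\nu(A)$ is a unit eigenvector for $\lambda_1$. This field is defined only up to sign, but all expressions below are even in $a$. Locally it is smooth, with $|Da|\le C|\nabla A|$. We write $\partial_aa:=(a\cdot\nabla)a$ and claim that, outside $\mathcal B$,
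\begin{equation}\label{e:tang}
|p|^2-(a\cdot p)^2\le C|Ap|^2,\qquad |\partial_aa\cdot p|\le C|\nabla A||Ap| .
\end{equation}
Indeed, $\lambda_2\ge c_1/2$ there. If $|\lambda_1|>c_1/4$, then $|p|\le C|Ap|$ and \eqref{e:tang} is clear. Otherwise $a$ is a unit vector near the point, so $\partial_aa\perp a$, and the component of $p$ orthogonal to $a$ is bounded by $C|Ap|$.

Integrate over $\T$ the divergence of the vector field $\mu\big(a(a\cdot p)-a\dv a+\partial_aa\big)$. The terms $(a\cdot p)\dv a$ cancel, and we obtain
\[
\int(a\cdot p)^2\mu=-\int(a\cdot Dp\,a)\,\mu-2\int(\partial_aa\cdot p)\,\mu+\int\big((\dv a)^2-\tr((Da)^2)\big)\mu .
\]
The first term on the right is at most $\mu_\ep(\T)/2\tau$. For the second we use \eqref{e:tang} outside $\mathcal B$, and $|\partial_aa\cdot p|\le C|\nabla A||p|$ on $\mathcal B$. Together with \eqref{e:B}--\eqref{e:tang}, this yields
\[
\int|p|^2\mu\le\frac{\mu_\ep(\T)}{2\tau}+C\int|\nabla A|^2\mu+C\tau^{-1}\omega^{1/2}.
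\]
The last two terms have bounded integral in $\tau$. By \eqref{e:heat},
\begin{equation}\label{e:mono}
\mathcal S_\ep(\tau_1)\le\mathcal S_\ep(\tau_2)+C\qquad\text{for }\ep^2\le\tau_1\le\tau_2\le1 .
\end{equation}

\textbf{Step 3: Conclusion.} Since $\mu_\ep^1\le C$, we have $\mathcal S_\ep(1)\le C$. Now let $\tau=(\ep s)^2\le1$ and $\Theta(x):=s^{1-n}\#(\cP\cap B_s(x))$. For $x\in\cP$,
\[
\sqrt\tau\,\mu_\ep^\tau(\ep x+\sqrt\tau y)\ge c\,\Theta(x)\exp(-|y|^2/2).
\]
Therefore
\[
\mathcal S_\ep(\tau)=\frac1N\sum_{x\in\cP}\int G_1(y)\log\big(\sqrt\tau\mu_\ep^\tau(\ep x+\sqrt\tau y)\big)\,dy\ge\frac1N\sum_{x\in\cP}\log\Theta(x)-C .
\]
For $s=1$ this gives $\mathcal S_\ep(\ep^2)\ge-C$, and \eqref{e:mono} yields $|\mathcal S_\ep|\le C$. For general $s$ we then have $\sum_{\cP}\log\Theta\le CN$. By Proposition \ref{p:density}(a), $\Theta\ge c_0$ at $s$-quiet points. The other points number $o(N)$ by \eqref{e:quiet}, and $\Theta\ge s^{1-n}$ at each of them. This proves \eqref{e:high}.
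\end{proof}

\section{The Gibbs--Thomson law}\label{s:GT}

\subsection{Almost all of the interface is planar}

\begin{proposition}\label{p:planar}
For every fixed $\rho\ge1$, $\#(\cP\setminus\cP_\rho)=o(N)$ as $\ep\to0$.
\end{proposition}

\begin{proof}
Fix $\Lambda\ge8$ and $s\ge\max\{\rho,s_\Lambda\}$. Let $Y_s$ be the set of $s$-quiet points $x\in\cP\setminus\cP_\rho$ with $\#(\cP\cap B_{2s}(x))\le\Lambda s^{n-1}$. By \eqref{e:quiet} and \eqref{e:high},
\begin{equation}\label{e:Y}
\#(\cP\setminus\cP_\rho)\le\#Y_s+CN/\log\Lambda+o(N).
\end{equation}
Let $\{x_i\}$ be a maximal $2s$-separated subset of $Y_s$. Then $\#Y_s\le\Lambda s^{n-1}\#\{x_i\}$, and the balls $B_s(x_i)$ are disjoint. By Proposition \ref{p:density}(b), each of them contains at least $c_\Lambda s^{n-1}$ points of $\cP_{\rho_\Lambda(s)}$. None contains a point of $\cP_{2s}$, for otherwise $x_i\in\cP_\rho$. Hence
\[
\#Y_s\le(\Lambda/c_\Lambda)\,\#\big(\cP_{\rho_\Lambda(s)}\setminus\cP_{2s}\big).
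\]

Choose admissible radii $s_1<\dots<s_k$ with $\rho_\Lambda(s_{j+1})\ge2s_j$. The sets $\cP_{\rho_\Lambda(s_j)}\setminus\cP_{2s_j}$ are pairwise disjoint, so for each $\ep$ one of them has at most $CN/k$ points. By \eqref{e:Y},
\[
\limsup_{\ep\to0}\frac1N\#(\cP\setminus\cP_\rho)\le\frac{C\Lambda}{c_\Lambda k}+\frac C{\log\Lambda}.
\]
We let $k\to\infty$ and then $\Lambda\to\infty$.
\end{proof}

Let $\varphi\ge0$ be a radial mollifier supported in $B_1$, and let $\varphi_K:=K^{-n}\varphi(\cdot/K)$.

\begin{lemma}\label{l:average}
Let $\mathsf F$ be either $e-\frac\sigma2|\nabla\zeta|$ or $T-\frac\sigma2|\nabla\zeta|P_\zeta$. For every fixed $K\ge1$,
\[
\limsup_{\ep\to0}N^{-1}\|\mathsf F*\varphi_K\|_1\le C/K .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: The planar profile.} Suppose first that $m=\gamma(t)$ with $t=t_0+\nu\cdot x$. Then $\mathsf F=\mathsf F_0(t)$ decays exponentially, and we claim that $\int\mathsf F_0\,dt=0$. Clearly $\int|\nabla\zeta|\,dt=2$ and $\int e\,dt=\sigma$. Since the chemical potential vanishes, \eqref{e:div} shows that $T\nu$ is constant, hence zero.

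For $\xi,\xi'\perp\nu$, the integral $\int|\delta_hm|^2dt$ depends only on $h\cdot\nu$. We may thus integrate by parts in $h$ along $\xi'$ in the last term of \eqref{e:T}. This gives
\[
\int\xi\cdot T\xi'\,dt=(\xi\cdot\xi')\int(W(m)+2e_0-e_0)\,dt=\sigma\,\xi\cdot\xi' .
\]
The claim follows, and it implies $|\mathsf F_0*\varphi_K|\le CK^{-2}$.

\textbf{Step 2: The general case.} By Proposition \ref{p:planar} and \eqref{e:quiet}, there is $\rho_\ep\to\infty$ such that all but $o(N)$ points of $\cP$ belong to $\cP_{\rho_\ep}$ and are $\rho_\ep$-quiet. Call such points good. Around any sequence of good points, and along a subsequence, $v$ converges in $C^1_{loc}$ to some $\hg(t_0+\nu\cdot x)$, and $q\to0$ in $L^2_{loc}$. Hence $m=g(v)+q$ converges in $L^2_{loc}$ to the planar profile, and $\mathsf F\to\mathsf F_0$ in $L^1_{loc}$.

It follows that $|\mathsf F*\varphi_K|\le CK^{-2}+o(1)$ on the $3K$-neighborhood of the good points. By Proposition \ref{p:density}(a) and a covering argument, that neighborhood has volume at most $CKN$. The $3K$-neighborhood of the other points of $\cP$ has volume $o(N)$, and $\mathsf F$ is bounded. In the remaining region $d>2K$, so by \eqref{e:tail} its contribution is at most $\int_{\{d>K\}}|\mathsf F|\le CN\exp(-cK/2)+o(N)$.
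\end{proof}

\subsection{The limit varifold}
The next lemma follows Sch\"atzle \cite{Sch}. Here we use $n\le3$.

\begin{lemma}\label{l:L4}
Let $V$ be any varifold with $\|V\|\ge|D\chi_E|$ that satisfies \eqref{e:GT} for some $w\in H^1(\T)$. Then $\|V\|(B_r(x))\le Cr^{n-1}$ for all $x$ and $r\le1$, and $V$ has mean curvature of norm at most $C$ in $L^4(\|V\|)$. The constant depends only on $\sigma$, $m_\beta$, and upper bounds for $\|V\|(\T)$ and $\|w\|_{H^1}$.
\end{lemma}

\begin{proof}
Let $\phi$ be smooth and non-increasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $r\le1/2$, take $X(y)=\phi(|y-x|/r)(y-x)$ in \eqref{e:GT}. Using $H^1\subset L^6$, we get
\[
\frac d{dr}\Big(r^{1-n}\int\phi\Big(\frac{|y-x|}r\Big)d\|V\|\Big)\ge-r^{-n}\delta V(X)\ge-Cr^{-n}\int_{B_r(x)}(|w|+r|\nabla w|)\ge-Cr^{-1/2}.
\]
This gives the density bound. By \ref{A3}, every smooth $\psi$ then satisfies $\int\psi^4d\|V\|\le C\|\psi\|_{H^1}^4$. We approximate $w$ by smooth functions and use the divergence theorem and $|D\chi_E|\le\|V\|$. This gives $|\delta V(X)|\le C\|X\|_{L^{4/3}(\|V\|)}$.
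\end{proof}

\begin{proof}[Proof of Theorem \ref{t:static}]
\textbf{Step 1: The first variation.} By Section \ref{s:prelim}, we may assume that $m_\ep\to m_E$, $\tw_\ep\rightharpoonup w$, $V_\ep\to V$ and $\mu_\ep\rightharpoonup\mu$. Since $\zeta_\ep\to2\chi_E-1$ in $L^1$, we have $\|V\|\ge|D\chi_E|$. By Lemma \ref{l:average}, the energy densities $\ep^{-1}e(\cdot/\ep)$ converge weakly to $\sigma\|V\|$, and $\int T_\ep:DX\to\sigma\delta V(X)$. Passing to the limit in \eqref{e:div2} gives \eqref{e:GT}. Lemma \ref{l:energy} and the bound $|\nabla\zeta|\le C\chi_\Gamma$ show that $c\|V\|\le\mu\le C\|V\|$. It remains to prove that $V$ is integral.

\textbf{Step 2: Rectifiability.} For fixed $\tau\in(0,1]$ we let $\ep\to0$ in Proposition \ref{p:entropy} and obtain
\[
\iint G_1(y)\log\big(\sqrt\tau\,\mu^\tau(x+\sqrt\tau y)\big)\,dy\,d\mu(x)\ge-C .
\]
By the density bound in Lemma \ref{l:L4}, the logarithm is bounded above. If $\mu$ has zero $(n-1)$-density at $x$, the same bound shows that the logarithm tends to $-\infty$ as $\tau\to0$, for every $y$. By Fatou's lemma, such points form a $\mu$-null set. Hence $V$ is rectifiable by \ref{A1}.

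\textbf{Step 3: Blow-up.} By Proposition \ref{p:planar} and Lemma \ref{l:average}, we can choose $K=K_\ep\to\infty$ so slowly that $K\ep\to0$ and
\begin{equation}\label{e:slow}
\big\|(T-\tfrac\sigma2|\nabla\zeta|P_\zeta)*\varphi_K\big\|_1=o(N),\qquad K^{n-1}\#(\cP\setminus\cP_{2K})=o(N).
\end{equation}
Let $x_0$ be a point at which $V$ has a tangent plane with multiplicity $\theta>0$. We choose coordinates $x=(x',x_n)$ in which the plane is $\{x_n=0\}$. We must show that $\theta\in\mathbb N$.

Take $r_k\to0$, and dilate by $1/r_k$ around $x_0$. Choose $\ep_k$ so small that $\ell:=K\ep_k/r_k\to0$, the errors in \eqref{e:slow} are $o(Nr_k^{n-1})$, and the dilated varifolds $V_{\ep_k}$ converge to the tangent plane. We denote by $\zeta_k$ and $v_k$ the dilations of $\zeta_{\ep_k}$ and $J_{\ep_k}*m_{\ep_k}$, and set $T_k(x):=r_kT_{\ep_k}(x_0+r_kx)$. Then
\begin{equation}\label{e:tilt}
\int_{B_3}|\nabla'\zeta_k|+\int_{B_3\cap\{|x_n|\ge1/4\}}|\nabla\zeta_k|\to0 .
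\end{equation}
Consequently the functions
\[
\theta_k(x'):=\frac12\int_{-1}^1|\partial_n\zeta_k(x',x_n)|\,dx_n
\]
converge weakly, as measures, to the constant $\theta$ on the unit ball $B_1'$ of $\R^{n-1}$.

Write \eqref{e:div2} as $\dv(T_\ep-\tw_\ep m_\ep I)=b_\ep-m_\ep\nabla\tw_\ep$, and note that
\[
r^{1-n}\int_{B_{3r}(x_0)}\big(|\tw_\ep|+r|\nabla\tw_\ep|\big)\le Cr^{1/2}.
\]
It follows that $\dv T_k=\dv R_k+b_k$, where $R_k$ and $b_k$ tend to zero in $L^1(B_3)$. We convolve this identity with $\varphi_\ell$, multiply it by a cut-off in $x_n$ that equals $1$ on $[-1/2,1/2]$ and is supported in $(-1,1)$, and integrate in $x_n$. Let $\bar\theta_k$ be the convolution of $\theta_k$ with the marginal of $\varphi_\ell$. By \eqref{e:slow} and \eqref{e:tilt}, the tangential components give
\[
\nabla'\bar\theta_k=\dv'R_k'+b_k'\quad\text{in }B_1',\qquad R_k'\to0\ \text{in }L^1,\qquad b_k'\ \text{bounded in }L^1 .
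\]

Let $\eta$ be a cut-off in $B_1'$, and let $\Phi$ be the fundamental solution of the Laplacian in $\R^{n-1}$. Then
\[
\eta\bar\theta_k=D^2\Phi*(\eta R_k')+\nabla\Phi*b_k'',
\]
where $b_k''$ is bounded in $L^1$ and supported in $B_1'$. The first term tends to zero in distributions, and also in measure by the weak-type $(1,1)$ estimate for singular integrals. The second is precompact in $L^1_{loc}$, and therefore converges there to $\eta\theta$. Thus $\bar\theta_k\to\theta$ in measure on $B'_{1/2}$.

\textbf{Step 4: Integrality.} Let $Z_k$ be the set of points of $\overline{B_1'}\times[-1,1]$ at which $|v_k|\le\kappa$ and either $\partial_nv_k=0$ or $|x_n|=1$. Consider a vertical segment that misses $Z_k$. On each component of $\{|v_k|\le\kappa\}$ in this segment, $\zeta_k$ passes monotonically from one of the values $\pm1$ to the other. So the continuous function $\theta_k$ is integer-valued outside the projection of $Z_k$.

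Take a maximal $2\ell$-separated subset of $Z_k$. Each of its points $x$ is within microscopic distance $1$ of a point of $\cP$, and these points of $\cP$ are distinct. By \eqref{e:slow}, only $o(\ell^{1-n})$ of them lie outside $\cP_{2K}$. For each of the other points $x$, the function $v$ is $C^1$-close, in microscopic variables, to a planar profile on the ball corresponding to $B_\ell(x)$. Hence $\int_{B_\ell(x)}|\nabla\zeta_k|\ge c\ell^{n-1}$. If $\partial_nv_k(x)=0$, the normal of that profile satisfies $|\nu_n|\le1/2$, and so $\int_{B_\ell(x)}|\nabla'\zeta_k|\ge c\ell^{n-1}$. By \eqref{e:tilt}, these points also number $o(\ell^{1-n})$.

The $\ell$-neighborhood of the projection of $Z_k$ therefore has vanishing measure. At every point $x'\in B_{1/2}'$ outside it, $\theta_k$ is a constant integer on $B_\ell'(x')$, so $\bar\theta_k(x')$ is an integer. By Step 3, $\theta\in\mathbb N$.
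\end{proof}

\section{The sharp-interface limit for all times}\label{s:global}

\begin{proof}[Proof of Theorem \ref{t:global}]
\textbf{Step 1: Compactness.} By \eqref{e:energy}, the energies are bounded uniformly in time and $\partial_tm_\ep$ is bounded in $L^2(0,\infty;H^{-1})$. Mollifying at scale $\ell\in(0,1)$ and using Lemma \ref{l:energy}, we get
\[
\|m_\ep(t)-m_\ep(s)\|_2^2\le C(\ep+\ell)+C\ell^{-2}|t-s| .
\]
By the Arzel\`a--Ascoli theorem, a subsequence converges in $L^2$, locally uniformly in $t$, to some $m_{E_t}$. By Helly's theorem, we may assume that $F_\ep(m_\ep(t))\to F(t)$ for all $t$.

\textbf{Step 2: The measures $\pi_t$.} Consider the maps
\[
t\mapsto Z_\ep(t):=\big(V_\ep(t),\tw_\ep(t),\cD_\ep(m_\ep(t))\big).
\]
They take values in the Polish space $\mathcal V\times L^2(\T)\times[0,\infty)$, where $\mathcal V$ is the compact set of varifolds with mass at most $C$. At times when $\cD_\ep\le\Lambda$, Theorem \ref{t:static} and a contradiction argument show that $\|\tw_\ep\|_{H^1}\le C(\Lambda)$. By \eqref{e:energy}, the remaining times have measure at most $C/\Lambda$. So the maps are tight, and a subsequence generates a Young measure \cite{Val}.

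For a.e.\ $t$, this measure is concentrated on the cluster points of the sequence $Z_\ep(t)$. Indeed, the truncated distance from any tail of that sequence is a Carath\'eodory integrand which vanishes along the tail. Let $\pi_t$ be the law of the first two components.

Let $(V,w,\mathsf D)$ be such a cluster point. By Theorem \ref{t:static}, $(V,w)$ is a Gibbs--Thomson pair for $E_t$ and $\sigma\|V\|(\T)=F(t)$. This proves (i). Along the corresponding subsequence, $\sqrt{\beta(1-m_\ep^2)}\,\nabla\tw_\ep\rightharpoonup\sqrt M\nabla w$ in $L^2(\T)$, so $M\|\nabla w\|_2^2\le\mathsf D$. Now (iii) follows from \eqref{e:energy} and the lower semicontinuity theorem for Young measures.

\textbf{Step 3: The flux.} By \eqref{e:w1}, $\nabla\tw_\ep$ is bounded in $L^2$ of space-time, and its weak limit is the barycenter $\langle\nabla w\rangle$. Again by \eqref{e:w1}, at each time $w_\ep=\tw_\ep$ outside a set of measure at most $C\ep$. Also, $\beta(1-m_\ep^2)\to M$ boundedly and in measure. Hence, on bounded time intervals,
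\begin{equation}\label{e:flux}
\sqrt{\beta(1-m_\ep^2)}\,\nabla w_\ep\rightharpoonup\sqrt M\,\langle\nabla w\rangle\qquad\text{in }L^2 .
\end{equation}
Passing to the limit in \eqref{e:GL} gives (ii).
\end{proof}

\section{Convergence to the classical flow}\label{s:classical}

We now show that the limit in Theorem \ref{t:global} coincides with the smooth solution $(\bar E_t,\bar w)$. After multiplying potentials, energies and time by constants, we may replace $\sigma$, $2m_\beta$ and $M$ by $1$ in \eqref{e:MS}, \eqref{e:GT} and Theorem \ref{t:global}(i)--(iii). Constants in this section may depend on the smooth solution, and are uniform in $t\in[0,t_*]$. Note that $\bar w$ is Lipschitz in $(x,t)$.

For a set $E$ with $|E|=|\bar E_t|$, we write
\[
u:=\chi_E-\chi_{\bar E_t},\qquad D:=\|\nabla(-\Delta)^{-1}u\|_2 ,
\]
so that $|\int u\phi|\le D\|\nabla\phi\|_2$ for $\phi\in H^1(\T)$. Let $\xi$ be a smooth extension of the outer normal of $\bar E_t$ with $|\xi|\le1$. Then
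\begin{equation}\label{e:calib}
\Per(E)\ge\int_E\dv\xi\ge\Per(\bar E_t)-CD .
\end{equation}

\subsection{A static stability estimate}

\begin{proposition}\label{p:stab}
There is $c_2>0$ such that, for every $\delta\in(0,1)$, there are $\eta,C_\delta>0$ with the following property. Let $t\in[0,t_*]$ and $|E|=|\bar E_t|$. Let $(V,w)$ be a Gibbs--Thomson pair for $E$ with $D\le\eta$ and $\|V\|(\T)\le\Per(\bar E_t)+\eta$. Then
\begin{equation}\label{e:stab}
c_2\|u\|_1^2-\int_{\T}(w-\bar w)u\,dx\le\delta D\,\|\nabla(w-\bar w)\|_2^2+C_\delta D^2 .
\end{equation}
\end{proposition}

\begin{proof}
We take $\eta,c_2\le1$ and put $R:=\|\nabla(w-\bar w)\|_2$.

\textbf{Step 1: Large $R$.} The function $u$ is bounded in $BV$ and $|u|=u^2$. Writing $u=(u-u*\varphi_\ell)+u*\varphi_\ell$ in one factor gives $\|u\|_1\le C\ell+CD/\ell$. Thus $\|u\|_1^2\le CD$. The left-hand side of \eqref{e:stab} is therefore at most $CD+DR$. This proves the claim when $R\ge C/\delta$. From now on we assume $R\le C/\delta$.

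\textbf{Step 2: Reduction to a graph.} Testing \eqref{e:GT} with $\xi$ and using \eqref{e:calib}, we bound the mean of $w$ when $\eta$ is small. By Lemma \ref{l:L4}, the mean curvature of $V$ is then bounded in $L^4(\|V\|)$ by a constant depending only on $\delta$.

We claim that, for small $\eta$, $V$ is the multiplicity-one varifold of $\partial E$, and $\partial E$ is a normal graph over $\Sigma:=\partial\bar E_t$ with arbitrarily small $C^1$ norm. Consider a sequence of admissible data with $\eta_k\to0$ and $t_k\to t$. By Step 1, $\chi_{E_k}\to\chi_{\bar E_t}$ in $L^1$. Any weak limit of $\|V_k\|$ therefore dominates $|D\chi_{\bar E_t}|$. Its mass is at most $\Per(\bar E_t)$, so the two measures coincide, and \ref{A2} applies. Finally, $\chi_{E_k}$ is constant on each component of the complement of the graph, and its value there is determined by the $L^1$ convergence. This proves the claim.

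Near $\Sigma$ we use normal coordinates $(y,s)$, with $s$ reparametrized so that the volume element is $d\cH(y)\,ds$ and $\bar E_t=\{s<0\}$. Then $E=\{s<h(y)\}$ near $\Sigma$, with $h$ small in $C^1(\Sigma)$, and
\[
\int u\phi\,dx=\int_\Sigma\int_0^{h(y)}\phi(y,s)\,ds\,d\cH(y).
\]
By the Cauchy--Schwarz inequality, first in $s$ and then in $y$, every $\phi\in H^1(\T)$ satisfies
\begin{equation}\label{e:strip}
\Big|\int u\phi-\int_\Sigma h\,\phi(y,0)\Big|+\Big|\int u\phi-\int_\Sigma h\,\phi(y,h)\Big|\le C\|h\|_3^{3/2}\|\nabla\phi\|_2 .
\end{equation}

\textbf{Step 3: Convexity of the area.} The area of the graph is $\mathcal A(h)=\int_\Sigma a(y,h,\nabla h)$. The integrand $a$ is smooth, and uniformly convex in its last variable for small $h$ and $\nabla h$. We test \eqref{e:GT} with fields that equal $\psi(y)\partial_s$ near $\Sigma$, and do the same for the smooth solution. This gives
\[
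\mathcal A'(h)[\psi]=\int_\Sigma w(y,h)\psi,\qquad \mathcal A'(0)[\psi]=\int_\Sigma\bar w(y,0)\psi
\]
for all $\psi\in C^1(\Sigma)$. Taking $\psi=h$ and subtracting, we obtain
\[
\int_\Sigma h\big(w(y,h)-\bar w(y,0)\big)\ge c\|h\|_{H^1}^2-C\|h\|_2^2 .
\]
Since $|\bar w(y,h)-\bar w(y,0)|\le C|h|$, we can apply \eqref{e:strip} to $\phi=w-\bar w$ and get
\begin{equation}\label{e:convex}
\int(w-\bar w)u\ge c\|h\|_{H^1}^2-C\|h\|_2^2-CR\,\|h\|_3^{3/2}.
\end{equation}
Here $c$ and $C$ do not depend on $\delta$.

\textbf{Step 4: Interpolation.} The Lipschitz function $\phi:=\sgn(h)(h^2-s^2)^+$ satisfies $\int u\phi=\frac23\|h\|_3^3$ and $\|\nabla\phi\|_2^2\le C\|h\|_3^3$. Hence $\|h\|_3^{3/2}\le CD$. Every function in $H^{1/2}(\Sigma)$ is the trace of a function in $H^1(\T)$ of comparable norm. So \eqref{e:strip} yields
\[
\|h\|_{H^{-1/2}(\Sigma)}\le CD .
\]
As $\Sigma$ has dimension at most two, $H^{1/3}(\Sigma)\subset L^3(\Sigma)$. Interpolating between $H^{-1/2}$ and $H^1$, we find
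\[
\|h\|_2^2\le CD^{4/3}\|h\|_{H^1}^{2/3},\qquad \|h\|_3^{3/2}\le CD^{2/3}\|h\|_{H^1}^{5/6}.
\]
By Young's inequality, the two negative terms in \eqref{e:convex} are together bounded in absolute value by
\[
\frac c2\|h\|_{H^1}^2+CD^2+C(DR^2)^{6/7}(D^2)^{1/7}\le\frac c2\|h\|_{H^1}^2+\delta DR^2+C_\delta D^2 .
\]
Since $\|u\|_1\le C\|h\|_{H^1}$, this proves \eqref{e:stab}.
\end{proof}

\subsection{Weak--strong uniqueness}

\begin{proof}[Proof of Theorem \ref{t:classical}]
Take any limit provided by Theorem \ref{t:global}. Then $E_0=\bar E_0$ and $F(0)=\Per(\bar E_0)$, and both flows conserve the volume. Let $u(t)$ and $D(t)$ correspond to $E=E_t$, and set
\[
\mathcal R(t):=\big\langle\|\nabla(w-\bar w)\|_2^2\big\rangle .
\]
We have $\partial_tu=\dv\langle\nabla(w-\bar w)\rangle\in L^2(0,t_*;H^{-1})$. Hence $D^2$ is absolutely continuous, and
\begin{equation}\label{e:D}
\frac d{dt}\frac{D^2}2=-\Big\langle\int(w-\bar w)u\,dx\Big\rangle .
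\end{equation}

\textbf{Step 1: A linear bound on the relative dissipation.} The smooth flow satisfies
\[
\Per(\bar E_t)+\int_0^t\|\nabla\bar w\|_2^2=\Per(\bar E_0).
\]
Subtracting this from Theorem \ref{t:global}(iii) and expanding the square, we get
\begin{align*}
F(t)-\Per(\bar E_t)+\int_0^t\mathcal R&\le-2\int_0^t\!\!\int\langle\nabla(w-\bar w)\rangle\cdot\nabla\bar w\\
&=2\int u(t)\bar w(t)-2\int_0^t\!\!\int u\,\partial_t\bar w .
\end{align*}
The last equality is the equation for $u$ tested with the Lipschitz function $\bar w$. Thus
\begin{equation}\label{e:linear}
F(t)-\Per(\bar E_t)+\int_0^t\mathcal R\le CD(t)+C\int_0^t\|u\|_1 .
\end{equation}
Moreover, $F(t)\ge\Per(E_t)$ for a.e.\ $t$, by Theorem \ref{t:global}(i). This extends to every $t$, because $F$ is non-increasing and the perimeter is lower semicontinuous. By \eqref{e:calib},
\begin{equation}\label{e:linear2}
\int_0^t\mathcal R\le CD(t)+C\int_0^t\|u\|_1 .
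\end{equation}

\textbf{Step 2: The two flows coincide.} Let $[0,t_0]$ be the largest interval on which $u=0$, and suppose that $t_0<t_*$. For small $\ell>0$, put
\[
\bar D:=\max_{[t_0,t_0+\ell]}D,\qquad Y^2:=\int_{t_0}^{t_0+\ell}\|u\|_1^2 .
\]
By \eqref{e:linear2}, $\int_{t_0}^{t_0+\ell}\mathcal R\le C(\bar D+Y)$.

Fix $\delta\in(0,1)$, and let $\eta$ be given by Proposition \ref{p:stab}. By \eqref{e:linear} and the continuity of $D$, if $\ell$ is small then $D\le\eta$ and $F(t)\le\Per(\bar E_t)+\eta$ on $[t_0,t_0+\ell]$. So \eqref{e:stab} holds for a.e.\ such $t$ and $\pi_t$-a.e.\ pair. Averaging it and using \eqref{e:D}, we obtain for $t\in[t_0,t_0+\ell]$
\[
\frac12D(t)^2+c_2\int_{t_0}^t\|u\|_1^2\le C\delta\,\bar D(\bar D+Y)+C_\delta\ell\,\bar D^2 .
\]
Hence $\bar D^2+Y^2\le C(\delta+C_\delta\ell)(\bar D^2+Y^2)$, with $C$ independent of $\delta$ and $\ell$. We choose first $\delta$ and then $\ell$ small, and conclude that $\bar D=0$. This contradicts the choice of $t_0$. Therefore $E_t=\bar E_t$ for all $t\in[0,t_*]$.

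\textbf{Step 3: Convergence of the energy and the dissipation.} With $u=0$, Step 1 gives $F(t)=\Per(\bar E_t)$ on $[0,t_*]$ and $\mathcal R=0$ a.e. The functions $t\mapsto F_\ep(m_\ep(t))$ are monotone and their limit is continuous, so they converge uniformly.

We return to the original units. The weak limit in \eqref{e:flux} is $\sqrt M\nabla\bar w$. By \eqref{e:energy},
\[
\int_0^{t_*}\cD_\ep(m_\ep)\,dt\to\sigma\Per(\bar E_0)-\sigma\Per(\bar E_{t_*})=M\int_0^{t_*}\|\nabla\bar w\|_2^2\,dt ,
\]
so the convergence in \eqref{e:flux} is strong on $(0,t_*)$. The limit does not depend on the subsequence, and hence the whole family converges.
\end{proof}

\end{document}
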